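\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\by}{\bm y}
\newcommand{\bv}{\bm v}
\newcommand{\bw}{\bm w}
\newcommand{\bz}{\bm z}
\newcommand{\bp}{\bm\varphi}
\DeclareMathOperator{\curl}{curl}
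\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Approximate Controllability of the Steady Navier--Stokes Equations\\ by Tangential Dirichlet Boundary Control}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which steady flows can be produced inside a closed planar container by sliding a small part of its wall. We prove that every solution of the stationary Navier--Stokes equations near a compact set with connected complement can be approximated on that set by steady flows in the whole container. The control is a time independent tangential velocity on an arbitrarily small arc, and the no-slip condition holds exactly on the rest of the boundary. The viscosity is arbitrary, and the target need not be small or nondegenerate. As a consequence, we identify the limit of the optimal cost in Dirichlet boundary control with interior observation as the penalty parameter tends to zero. The result is a nonlinear effect: it fails for the Stokes equations in a disc, even if the entire wall is controlled.
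\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain with boundary $\Gamma$, let $\Sigma\subset\Gamma$ be a smooth open arc with unit tangent $\bm\tau$, and let $\Omega_o\Subset\Omega$ be an observation region. We study the problem of choosing a wall speed $u\in L^2(\Sigma)$, extended by zero to $\Gamma$, to minimize
\begin{equation}\label{cost}
J_\gamma(\by,u)=\frac12\norm{\by-\by_d}^2_{L^2(\Omega_o)}+\frac\gamma2\norm u^2_{L^2(\Sigma)},\qquad\gamma>0,
\end{equation}
where the state solves the stationary Navier--Stokes equations
\begin{subequations}\label{state}
\begin{alignat}{2}
-\nu\Delta\by+(\by\cdot\nabla)\by+\nabla p=\bm f,\qquad \nabla\cdot\by&=0&\quad&\text{in }\Omega,\label{NS}\\
\by&=u\bm\tau&&\text{on }\Gamma.\label{BC}
\end{alignat}
\end{subequations}
No fluid crosses the wall. The lid driven cavity is a standard example.

Dirichlet boundary control of fluids has been studied for a long time; see, e.g., \cite{GHS}. Hu, Mateos, Singler, and Zhang \cite{HMSZ} analyzed and discretized the $L^2$ Dirichlet control problem for a convection diffusion equation as a step towards the Navier--Stokes equations, and tangential control of the Stokes system was treated in \cite{GHMSZ}. These works explain how to compute an optimal control for fixed $\gamma$. They leave open how much the control can achieve. Every state solves \eqref{NS} in $\Omega_o$, so the target $\by_d$ must be close to a local solution if the cost is to be small. We ask whether there is any other obstruction.

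For linear elliptic equations with full Dirichlet data, such questions are answered by Runge's theorem and its extensions \cite{Lax,Malgrange}; see \cite{GH,HS} for the Stokes system. The proofs use duality, and the approximating solutions are typically very large outside the observation region. For this reason they do not extend to nonlinear equations by perturbation. The linear theory does apply to the linearization of a semilinear equation about a given solution, as in \cite{JNS}. The closest result for large solutions that we know is the recent Runge theorem of Pellegrino and Teixeira \cite{PT} for the $p$-Laplace equation, which relies on the convex variational structure of that equation.

For the time dependent Navier--Stokes equations with no-slip walls, the global controllability questions of J.-L.~Lions were recently answered in \cite{HLZ,LLWZ}. A normal control suffices in \cite{LLWZ}, and controls in a prescribed direction, including the tangential one, are considered in \cite{scalar}. These constructions use controls that vary rapidly in time, and they do not produce steady states. We are not aware of an earlier approximate controllability result for large solutions of the stationary equations, even with a vector control on the whole boundary.

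We prove that there is no other obstruction. Let $K\subset\Omega$ be compact with $\Omega\setminus K$ connected, and let $\bv$ be any solution of \eqref{NS} near $K$. Then for all $j\ge0$ and $\varepsilon>0$, there exist $u\in C_c^\infty(\Sigma)$ and a solution of \eqref{state} with
\[
\norm{\by-\bv}_{C^j(K)}<\varepsilon .
\]
It follows that the optimal cost converges, as $\gamma\to0$, to half the squared distance from $\by_d$ to the set of local solutions. This limit does not depend on the container or on the controlled arc.

The proof has two parts. We first allow blowing and suction through $\Sigma$. We add a very fast potential flow in a comb of thin channels, and use the convection diffusion equation for the vorticity to carry prescribed values along the channels. Adding a large potential flow is the idea behind Coron's return method \cite{Coron}, and the fact that a large drift makes solutions constant along streamlines is well known \cite{BHN}. A large exact solution is also used to enlarge the domain of a given solution in \cite{PT}. Our new observation is that, if the prescribed vorticity is constant on each channel, then no estimate of the potential flow is needed at the channel edges. The flow can therefore be taken from Runge's classical theorem.

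We then remove the blowing and suction. A wall speed that oscillates in space, without reflection symmetry, pumps fluid along the wall in a thin layer. A slow variation of the pumped flux acts on the interior flow as a normal velocity. This is a stationary form of steady streaming \cite{Riley}. Time periodic streaming layers, estimated by Hardy's inequality, are used for control in \cite{LLWZ}. In our stationary layer the effect vanishes at second order, and we show that it does not vanish at third order.

Sections~\ref{sec:lin} and \ref{sec:cell} treat the linearized equation and the wall layer. We state and prove the main result in Section~\ref{sec:main}, and show in Section~\ref{sec:stokes} that it fails for the Stokes equations.

\section{Analysis of the Linearized State Equation}\label{sec:lin}

Throughout the paper, $\Omega$ is a bounded connected Lipschitz domain, $\Sigma$ is a nonempty open $C^\infty$ arc of $\Gamma$, and $\bm f\in C^\infty(\R^2)^2$. After dividing the velocity by $\nu$, and the pressure and the force by $\nu^2$, we may assume $\nu=1$ in all proofs.

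For a bounded open set $O$, let $\cD(O)$ be the space of solenoidal fields in $C_c^\infty(O)^2$. Let $V(O)$ be its closure in $H^1_0(O)^2$, with norm $\norm{\nabla\cdot}_{L^2}$, and write $V=V(\Omega)$. For solenoidal fields $\by,\bz\in H^1\cap L^4$ and $\bp\in V(O)$, define
\[
\langle A\by,\bp\rangle=(\nabla\by,\nabla\bp),\qquad
\langle\cB(\by,\bz),\bp\rangle=((\by\cdot\nabla)\bz,\bp)=-((\by\cdot\nabla)\bp,\bz),
\]
\[
\cN(\by)=A\by+\cB(\by,\by)-\bm f,\qquad L_{\by}\bz=A\bz+\cB(\by,\bz)+\cB(\bz,\by).
\]
We have $\norm{\cB(\by,\bz)}_{V(O)'}\le\norm{\by}_{L^4}\norm{\bz}_{L^4}$. Hence $L_{\by}-A$ is compact from $V(O)$ to $V(O)'$, and $L_{\by}$ is a Fredholm operator.

A \emph{solution} of \eqref{NS} is a solenoidal $\by\in H^1(\Omega)^2$ with $\cN(\by)=0$ in $V'$. It has an associated pressure. We use the standard local regularity theory \cite{Galdi}. A bound in $H^1$, together with a bound for the force in $L^2$, gives a bound in $H^2_{\rm loc}$. There are bounds for all derivatives wherever the force is smooth, and these hold up to a smooth boundary arc that carries smooth data.

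We write $\nabla^\perp=(-\partial_2,\partial_1)$ and $\{\psi,\omega\}=\nabla^\perp\psi\cdot\nabla\omega$. If $\by=\nabla^\perp\psi$, then
\begin{equation}\label{curl}
\curl\by=\Delta\psi,\qquad \curl\big(-\Delta\by+(\by\cdot\nabla)\by\big)=-\Delta^2\psi+\{\psi,\Delta\psi\}.
\end{equation}

\subsection{Interior controls}

\begin{lemma}\label{UC}
Let $O$ be open and connected, and let $\by\in C^\infty(O)^2$. Suppose $\bp\in H^1_{\rm loc}(O)^2$ is solenoidal and
\[
(\nabla\bz,\nabla\bp)+((\by\cdot\nabla)\bz+(\bz\cdot\nabla)\by,\bp)=0\qquad\forall\bz\in\cD(O).
\]
If $\bp$ vanishes on a nonempty open subset of $O$, then $\bp=0$.
\end{lemma}

\begin{proof}
On each disc in $O$ we have $\bp=\nabla^\perp\zeta$, where $\Delta^2\zeta=\sum_{1\le|\alpha|\le3}a_\alpha\partial^\alpha\zeta$ with smooth coefficients. Thus $\zeta$ is smooth. By Protter's theorem \cite{Protter}, a smooth solution of $|\Delta^2\zeta|\le C\sum_{|\alpha|\le3}|\partial^\alpha\zeta|$ on a connected open set is zero if it vanishes on a nonempty open subset. Apply this to $\zeta$ minus a constant, along a chain of discs.
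\end{proof}

\begin{lemma}\label{interior}
Let $O$ be bounded, open and connected, let $E\subset O$ be an open disc, and let $\bv\in (H^1\cap L^4\cap C^\infty)(O)^2$ be solenoidal. There exist $\bm e_1,\dots,\bm e_m\in C_c^\infty(E)^2$ and a continuous map $\bm r\mapsto(\bw(\bm r),t(\bm r))\in V(O)\times\R^m$, defined near $0\in V(O)'$ and vanishing at $0$, such that
\[
\cN(\bv+\bw(\bm r))=\cN(\bv)+\bm r+\textstyle\sum_jt_j(\bm r)\bm e_j\quad\text{in }V(O)'.
\]
\end{lemma}

\begin{proof}
The annihilator of the range of $L_{\bv}$ has finite dimension. By Lemma~\ref{UC}, restriction to $E$ is injective on it, so we can choose the $\bm e_j$ dual to a basis of it. Then $(\bw,t)\mapsto L_{\bv}\bw-\sum_jt_j\bm e_j$ is onto. Apply the inverse function theorem on a complement of its kernel.
\end{proof}

\subsection{Boundary controls}\label{sec:bdry}

Let $\BB$ be an open disc centered on $\Sigma$. We take it so small that $\Sigma_0=\Gamma\cap\BB$ is a subarc of $\Sigma$ which divides $\BB$ into the two connected sets $\BB\cap\Omega$ and $\BB\setminus\overline\Omega$. Set
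\[
\tO=\Omega\cup\BB,\qquad X=V(\tO)|_\Omega,\qquad X_\infty=\cD(\tO)|_\Omega .
\]
Let $s$ be arclength on $\Sigma_0$ and let $\bm n$ be the inward normal, with $(\bm\tau,\bm n)$ positively oriented. The trace of $\bz\in X_\infty+V$ is smooth, is compactly supported in $\Sigma_0$, and has zero total flux. Hence there is a unique $Q[\bz]\in C_c^\infty(\Sigma_0)$ with $\partial_sQ[\bz]=\bz\cdot\bm n$. The trace is tangential exactly when $Q[\bz]=0$.

\begin{lemma}\label{boundary}
Let $\by\in H^1(\Omega)^2$ be solenoidal, smooth in $\Omega$, and smooth up to the boundary near some point of $\Sigma_0$. There exist $\bz_1,\dots,\bz_m\in X_\infty$ and a bounded linear operator $T:V'\to V\times\R^m$ such that, with $\bz_t=\sum_jt_j\bz_j$,
\[
(\bw,t)=T\bm r\quad\Longrightarrow\quad L_{\by}(\bw+\bz_t)=\bm r\ \text{ in }V'.
\]
Moreover, $T-(A^{-1},0)$ is compact.
\end{lemma}

\begin{proof}
Suppose $\bp\in V$ annihilates $L_{\by}X_\infty$. Extend $\by$ smoothly to a small disc $\BB'\subset\BB$ around the given point, and extend $\bp$ by zero. Lemma~\ref{UC} on $\Omega\cup\BB'$ gives $\bp=0$. Since $L_{\by}V$ is closed and has finite codimension, finitely many $L_{\by}\bz_j$ span a complement of it. Let $T$ be a bounded right inverse of $(\bw,t)\mapsto L_{\by}(\bw+\bz_t)$. Compactness follows from $\bw-A^{-1}\bm r=-A^{-1}\big((L_{\by}-A)\bw+L_{\by}\bz_t\big)$.
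\end{proof}

\section{A Periodic Wall Layer}\label{sec:cell}

Next, we construct exact solutions above a flat impermeable wall which decay away from the wall and carry a prescribed small flux along it. The variables are $(X,Y)\in\mathbb T\times(0,\infty)$, where $\mathbb T=\R/2\pi\mathbb Z$, and a bar denotes the mean over $X$. For $\lambda\in\{1/4,1/2\}$, let $E^j_\lambda$ be the space of functions $F$ with $e^{\lambda Y}F\in H^j$, and let $E^\infty_\lambda=\bigcap_jE^j_\lambda$.

The operator $\Delta^2$ has a bounded right inverse $\cR:E^j_\lambda\to E^{j+4}_\lambda$ for all $j\ge0$, defined as follows. On the mean, we integrate four times from $Y=\infty$. On functions of mean zero, we solve with $F=F_Y=0$ at $Y=0$. To see that this is possible, write the weak problem in terms of $e^{\lambda Y}F$. Its quadratic form has the symbol
\[
(\xi^2+l^2-\lambda^2)^2-4\lambda^2\xi^2=\xi^4+2\xi^2(l^2-3\lambda^2)+(l^2-\lambda^2)^2\ge c(1+\xi^2+l^2)^2,\qquad |l|\ge1,
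\]
so the Lax--Milgram theorem and elliptic regularity apply. Every function in the range of $\cR$ is constant on $Y=0$.

\begin{lemma}\label{cell}
There exist absolute constants $a_0,b_0,q_0>0$ and a smooth map $(a,b)\mapsto\Theta(a,b)\in E^\infty_{1/2}$, defined for $|a|\le a_0$ and $|b|\le b_0$, with $\Theta(0,0)=0$ and the following properties.
\begin{enumerate}
\item[(i)] $\Delta^2\Theta=\{\Theta,\Delta\Theta\}$, and $\Theta$ equals a constant $c(a,b)$ on $Y=0$.
\item[(ii)] $2Y|\nabla\Theta|\le e^{-Y/4}/16$.
\item[(iii)] For $H\in E^\infty_{1/4}$, the equation $\Delta^2\Theta_1-\{\Theta,\Delta\Theta_1\}-\{\Theta_1,\Delta\Theta\}=H$ has a solution $\Theta_1\in E^\infty_{1/4}$ that is constant on $Y=0$. It is linear in $H$ and smooth in $(a,b,H)$.
\item[(iv)] $c(a,0)=0$ for all $a$. There is a smooth function $\hat b:[-2q_0,2q_0]\to[-b_0,b_0]$ with $\hat b(0)=0$ and $c(a_0,\hat b(q))=q$.
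\end{enumerate}
\end{lemma}

\begin{proof}
Start from the biharmonic function
\[
\Theta_0=a\,Ye^{-Y}\sin X+b\,Ye^{-2Y}\cos2X .
\]
For $j\ge4$, the bilinear map $(F,G)\mapsto\cR\{F,\Delta G\}$ is bounded from $E^j_\lambda\times E^j_{\lambda'}$ to $E^{j+1}_{\max(\lambda,\lambda')}$. For small $(a,b)$, the implicit function theorem gives a unique small solution of $\Theta=\Theta_0+\cR\{\Theta,\Delta\Theta\}$ in $E^4_{1/2}$. It is analytic in $(a,b)$ and has norm $O(|a|+|b|)$. Since the bilinear map gains a derivative, the solution and its parameter derivatives lie in every $E^j_{1/2}$. This proves (i), and (ii) holds for small $(a,b)$. For (iii), solve $\Theta_1=\cR(H+\{\Theta,\Delta\Theta_1\}+\{\Theta_1,\Delta\Theta\})$ by a Neumann series in $E^4_{1/4}$, and bootstrap in the same way.

The equation for $\Theta$ is invariant under $F(X,Y)\mapsto-F(-X,Y)$. By uniqueness, $\Theta(a,0)$ is odd in $X$, and so $c(a,0)=0$. It remains to compute the leading term of $c$. Integration by parts in $X$ gives $\overline{\{\Theta,\Delta\Theta\}}=\partial_Y^2\,\overline{\Theta_X\Theta_Y}$. Since $\Theta$ decays, we obtain $\overline\Theta{}''=\overline{\Theta_X\Theta_Y}$ and
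\[
c(a,b)=\int_0^\infty Y\,\overline{\Theta_X\Theta_Y}\,dY .
\]
A Fourier mode $S(Y)\sin lX+C(Y)\cos lX$ contributes $\frac l2(SC'-CS')$ to $\overline{\Theta_X\Theta_Y}$. Thus $c$ has no quadratic terms, and its cubic terms involve only the modes $l=1,2$ of $\cR\{\Theta_0,\Delta\Theta_0\}$.

We have $\Delta\Theta_0=-2ae^{-Y}\sin X-4be^{-2Y}\cos2X$, and therefore
\[
\{\Theta_0,\Delta\Theta_0\}=ab\,(4Y-3)e^{-3Y}\cos X+a^2e^{-2Y}\sin2X+(\text{modes }3,4).
\]
Solving the two ordinary differential equations gives
\[
\cR\{\Theta_0,\Delta\Theta_0\}=ab\,P(Y)\cos X+\frac{a^2}{32}Y^2e^{-2Y}\sin2X+(\text{modes }3,4),
\]
where $P(Y)=\frac1{64}\big[(4Y+3)e^{-3Y}+(2Y-3)e^{-Y}\big]$. With $S=Ye^{-Y}$, the mode $l=1$ contributes $a^2b$ times
\[
\frac12\int_0^\infty Y(SP'-PS')\,dY=-\frac12\int_0^\infty P\,(3Y-2Y^2)e^{-Y}dY=-\frac1{128}\Big(\frac9{16}-\frac34\Big)=\frac3{2048}.
\]
The mode $l=2$ contributes $a^2b$ times $-\frac1{32}\int_0^\infty Y^3e^{-4Y}dY=-\frac3{4096}$. Hence
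\begin{equation}\label{cubic}
c(a,b)=\frac3{4096}\,a^2b+O(a^4+b^4).
\end{equation}
As $c$ is analytic, $\partial_bc(a_0,0)\ne0$ for small $a_0>0$. The inverse function theorem now gives (iv).
\end{proof}

\section{Controllability Analysis}\label{sec:main}

\subsection{Assumptions and Main Result}

We prove a statement that is more general than the one in the introduction: a steady force in a connected region that reaches $\Sigma$ can be replaced by a steady motion of the wall. Let $\BB$ be as in Section~\ref{sec:bdry}, and assume the following.
\begin{description}
\item[(A1)] $G\subset\Omega$ is open and connected, and contains $\Omega\cap\BB$.
\item[(A2)] $\bv\in H^1(\Omega)^2\cap C^\infty(\Omega)^2$ is solenoidal, $\pi\in C^\infty(\Omega)$, and both vanish in $\Omega\cap\BB$.
\item[(A3)] The residual $\bm g=-\nu\Delta\bv+(\bv\cdot\nabla)\bv+\nabla\pi-\bm f$ belongs to $L^2(\Omega)^2$ and vanishes a.e.\ in $\Omega\setminus G$.
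\end{description}
The set $\Omega\setminus G$ may touch the wall. The trace of $\bv$ need not vanish, so a fixed inflow and outflow away from $\BB$ are allowed.

\begin{theorem}\label{main}
Let $\nu>0$ and assume {\bf(A1)}--{\bf(A3)}. For every $\varepsilon>0$ there exist $u\in C_c^\infty(\Sigma)$ and a solution $\by$ of \eqref{NS} such that
\[
\by=\bv+u\bm\tau\ \text{ on }\Gamma,\qquad \norm{\by-\bv}_{H^1(\Omega\setminus G)}<\varepsilon .
\]
\end{theorem}

\begin{corollary}\label{runge}
Let $K\subset\Omega$ be compact with $\Omega\setminus K$ connected, and let $(\bv,\pi)$ be a smooth solution of \eqref{NS} in a neighborhood of $K$. For all $j\ge0$ and $\varepsilon>0$, there exist $u\in C_c^\infty(\Sigma)$ and a solution $\by$ of \eqref{state} with $\norm{\by-\bv}_{C^j(K)}<\varepsilon$.
\end{corollary}

\begin{corollary}\label{limit}
Let $\Omega_o\Subset\Omega$ be open with $\Omega\setminus\overline{\Omega}_o$ connected, and let $\by_d\in L^2(\Omega_o)^2$. Let $\mathcal F$ be the set of velocities of smooth solutions of \eqref{NS} near $\overline\Omega_o$. Let $m_\gamma$ be the infimum of \eqref{cost} over all $(\by,u)\in H^1(\Omega)^2\times L^2(\Sigma)$ satisfying \eqref{state}. Then
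\[
\lim_{\gamma\to0}m_\gamma=\frac12\inf_{\bv\in\mathcal F}\norm{\bv-\by_d}^2_{L^2(\Omega_o)}.
\]
\end{corollary}

\begin{remark}
The connectedness assumption in Corollary~\ref{runge} cannot be dropped. If $\bm f=0$ and $K$ bounds a disc in $\Omega$ centered at the origin, then $x/|x|^2$ is a solution near $K$. It has nonzero flux through $K$, so it cannot be approximated. Also, \eqref{state} may have several solutions for one control. The results provide one solution near the target, and say nothing about the others.
\end{remark}

\subsection{Proof of Main Result}

We divide the proof into seven steps. Steps 1--4 prove the result with a vector control on $\Sigma_0$. Steps 5--7 remove its normal component.

\subsubsection{Step 1: Localization of the force.}

Fix an open disc $E$ with $\overline E\subset\BB\setminus\overline\Omega$. We modify $\bm f$ outside $\overline\Omega$ so that it vanishes on $\overline E$. Extend $\bv$ and $\pi$ by zero to $\tO$, and set $\bm g=-\bm f$ in $\BB\setminus\Omega$. Then $\cN(\bv)=\bm g$ in $V(\tO)'$, and $\bm g$ vanishes a.e.\ outside the connected open set $\widetilde G=(G\cup\BB)\setminus\overline E$.

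Let $S\subset\widetilde G$ be a finite union of disjoint closed squares, one of which lies in $\BB\setminus\overline\Omega$. We can choose $S$ so that $\norm{\bm g1_S-\bm g}_{L^2}$ is as small as we like. For a suitable $S$, Lemma~\ref{interior} on $\tO$ gives, for all small $\bm r\in V(\tO)'$, a field $\bv^{\bm r}\in\bv+V(\tO)$ that depends continuously on $\bm r$ and satisfies
\begin{equation}\label{family}
\cN(\bv^{\bm r})=\bm g1_S+\bm r+\textstyle\sum_jt_j\bm e_j,\qquad\norm{\bv^{\bm r}-\bv}_{H^1}<\varepsilon .
\end{equation}
Here the $t_j$ are bounded and the $\bm e_j$ are supported in $E$.

Join the squares by thin corridors along a tree, and thicken the result slightly. This gives a Jordan domain $D$ with $S\subset D$ and $\overline D\subset\widetilde G$. The connected set $\BB\setminus\overline\Omega$ meets both $D$ and its complement, so it contains a point of $\partial D$. By the theorems of Riemann and Carath\'eodory, there is a conformal map $\Phi$ from a half plane onto $D$ that sends $\infty$ to this point. After a translation, the half plane is $\{(\xi,\eta):\xi>-\ell\}$ with $\ell>0$, and for some $L>1$,
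\begin{equation}\label{geometry}
\Phi^{-1}(S)\subset\{\xi>0\},\qquad\Phi^{-1}\big(S\cup(D\cap\overline\Omega)\big)\subset\{\xi<L-1,\ |\eta|<L-1\}.
\end{equation}
For $0<d<\ell/2$, define
\[
R=(-d,L)\times(-L,L),\qquad R_-=R\cap\{\xi<0\},\qquad R_+=R\cap\{\xi>0\},
\]
\[
O=(-2d/3,-d/3)\times(-L,L),\qquad O'=O\cap\{|\eta|<L-1/2\}.
\]
In Steps 1--4, derivatives of functions on the half plane are taken in $(\xi,\eta)$. Put $\mu=|\Phi'|^2$ and $F=\mu\,(\curl\bm f)\circ\Phi$. By \eqref{curl}, the curl of \eqref{NS} becomes $\cM\psi=F$, where
\[
\cM\psi=-\Delta(\mu^{-1}\Delta\psi)+\{\psi,\mu^{-1}\Delta\psi\}.
\]

Let $\sigma\in L^2(O)$, extended by zero. Let $\bm r(\sigma)$ be the $L^2$ field, supported in $\Phi(\overline O)$, whose pullback as a one-form is $-\big(\int_{-L}^\eta\sigma\,d\eta'\big)d\xi$ on $O$. Then $\mu\,(\curl\bm r(\sigma))\circ\Phi=\sigma$ for $|\eta|<L$. Write $\bv_\sigma=\bv^{\bm r(\sigma)}$. Let $\psi_\sigma$ be the pullback of its stream function in $D$, with $\psi_\sigma(0)=0$, and let $\omega_\sigma=\mu^{-1}\Delta\psi_\sigma$. By \eqref{family},
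\begin{equation}\label{collar}
-\Delta\omega_\sigma+\{\psi_\sigma,\omega_\sigma\}=F+\sigma\quad\text{in }R_-.
\end{equation}

For $\vartheta\in L^4(R)$, let $\mathcal G\vartheta$ be the Newtonian potential of $\mu\vartheta1_R$. There is $C_0\ge1$, independent of $d$, such that
\[
\norm{\nabla\mathcal G\vartheta}_{L^\infty(R)}\le C_0\norm\vartheta_{L^4(R)},\qquad
\norm\theta_{L^4(R)}\le C_0\norm{\nabla\theta}_{L^2(R)}\quad\forall\theta\in H^1_0(R).
\]
The function $\omega_0$ does not depend on $d$. We can therefore fix first $d$ and then $\rho>0$ so small that $\bv_\sigma$ is defined and
\begin{equation}\label{thin}
4C_0^2\norm{\omega_\sigma}_{L^2(R_-)}\le1\qquad\text{whenever }\norm\sigma_{L^2(O)}\le\rho .
\end{equation}
From now on $\norm\sigma_{L^2(O)}\le\rho$. By interior regularity, $\psi_\sigma$ is bounded in $H^3(R)$. The force is smooth near the segment $\{0\}\times[-L,L]$, so the functions $\omega_\sigma(0,\cdot)$ are uniformly Lipschitz on $[-L,L]$. The embedding $L^2\subset V(\tO)'$ is compact. Hence, if $\sigma_j\rightharpoonup\sigma$, then $\psi_{\sigma_j}\to\psi_\sigma$ weakly in $H^3(R)$ and strongly in $C^1(\overline R)$.

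Finally, we set
\[
h_\sigma(\xi,\eta)=\omega_\sigma(\min\{\xi,0\},\eta),\qquad M=1+\sup_\sigma\norm{h_\sigma-\omega_\sigma}_{L^4(R_+)}.
\]
We will replace the vorticity $\omega_\sigma$ in $R_+$ by a function close to $h_\sigma$. The parameter $\sigma$ will absorb the error made in gluing the new flow to the old one.

\subsubsection{Step 2: Two potential flows.}

The first potential flow hides from $R_-$ the velocity induced by a change of vorticity in $R_+$. Let $\kappa\in(0,1]$, to be fixed in Step 4.

\begin{lemma}\label{BS}
There is a bounded linear operator $\cS:L^4(R)\to W^{2,4}(R)$ with $\Delta\cS\vartheta=\mu\vartheta$, $(\cS\vartheta)(0)=0$, and
\[
\norm{\nabla\cS\vartheta}_{L^\infty(R_-)}\le C_0\norm\vartheta_{L^4(R_-)}+\frac\kappa M\norm\vartheta_{L^4(R_+)}.
\]
\end{lemma}

\begin{proof}
Let $U=\mathcal G(1_{R_+}\vartheta)$. This function is harmonic for $\xi<0$, and its $C^{1,1/2}$ norm on any bounded set is at most $C\norm\vartheta_{L^4(R_+)}$. For small $\lambda>0$, the gradient of $U(\xi-\lambda,\eta)$ differs from $\nabla U$ on $R_-$ by at most $C\lambda^{1/2}\norm\vartheta_{L^4(R_+)}$. The translate is harmonic in $\{\xi<\lambda\}$, and this half plane contains a closed disc with $\overline{R}_-$ in its interior. Its Taylor polynomials at the center of the disc are harmonic and linear in $\vartheta$. They converge in $C^1(\overline R_-)$, uniformly for $\norm\vartheta_{L^4(R_+)}\le1$. Take $\lambda$ small and the degree large, subtract the polynomial from $\mathcal G\vartheta$, and normalize by a constant.
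\end{proof}

The second potential flow is fast in thin channels. For $k\ge2$, divide $[-L,L]$ into $k$ equal cells. Let $J_i$ be the open middle half of the $i$th cell, and let $I_i$ be its closed middle quarter. The compact sets
\[
K_k^0=\overline R\setminus\bigcup_i\big((1/k,\infty)\times J_i\big),\qquad K_k^1=\bigcup_i\,[2/k,L]\times I_i
\]
are disjoint, and their union has connected complement. By Runge's theorem, there is a complex polynomial $P_k(\xi+\mathrm i\eta)$ within $1/k$ of $0$ on $K^0_k$ and within $1/k$ of $k^2$ on $K^1_k$. The field $\bm W_k=(\operatorname{Re}P_k,-\operatorname{Im}P_k)$ equals $\nabla^\perp\Psi_k$ for a harmonic polynomial $\Psi_k$ with $\Psi_k(0)=0$, and
\begin{equation}\label{W}
|\bm W_k|\le1/k\ \text{ on }K^0_k\supset\overline R_-,\qquad|\bm W_k-(k^2,0)|\le1/k\ \text{ on }K^1_k .
\end{equation}
We have no bound for $\bm W_k$ in the rest of $R$. We therefore replace $h_\sigma$ by a function that is locally constant there.

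Let $\varpi_k$ be the continuous piecewise linear function that fixes the endpoints of the cells and maps each $J_i$ to its midpoint. Then $|\varpi_k'|\le2$ and $|\varpi_k(\eta)-\eta|\le L/k$. Define $h_{\sigma,k}=\omega_\sigma$ in $R_-$, and
\[
h_{\sigma,k}(\xi,\eta)=\omega_\sigma\big(0,\ \eta+\min\{k\xi,1\}(\varpi_k(\eta)-\eta)\big)\quad\text{in }R_+.
\]
Uniformly in $\sigma$ and $k$, we have
\begin{equation}\label{h}
\norm{h_{\sigma,k}}_{H^1(R)}\le C,\qquad|h_{\sigma,k}-h_\sigma|\le C/k,\qquad\nabla h_{\sigma,k}=0\ \text{ in }R\setminus K_k^0 .
\end{equation}

\subsubsection{Step 3: Estimate for the vorticity.}

Let $\cK$ be the set of $(\sigma,\vartheta)\in L^2(O)\times L^4(R)$ with
\[
\norm\sigma_{L^2(O)}\le\rho,\qquad\norm\vartheta_{L^4(R_-)}\le\kappa,\qquad\norm\vartheta_{L^4(R_+)}\le M .
\]
For $(\sigma,\vartheta)\in\cK$, Lemma~\ref{BS} gives
\begin{equation}\label{small}
\norm{\nabla\cS\vartheta}_{L^\infty(R_-)}\le2C_0\kappa .
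\end{equation}
Put $\bm\beta=\nabla^\perp(\psi_\sigma+\cS\vartheta)$. These fields form a relatively compact subset of $C(\overline R)^2$. Since $\bm\beta+\bm W_k$ is bounded and solenoidal, the convection diffusion problem
\begin{equation}\label{CD}
-\Delta\omega+(\bm\beta+\bm W_k)\cdot\nabla\omega=F+\sigma\ \text{ in }R,\qquad\omega-h_{\sigma,k}\in H^1_0(R),
\end{equation}
has a unique solution. We set $\vartheta'=\omega-\omega_\sigma$. Subtracting \eqref{collar} gives
\begin{equation}\label{diff}
-\Delta\vartheta'+(\bm\beta+\bm W_k)\cdot\nabla\vartheta'=-\nabla\cdot\bm j\ \text{ in }R_-,\qquad\bm j=\omega_\sigma(\nabla^\perp\cS\vartheta+\bm W_k).
\end{equation}
By \eqref{thin}, \eqref{W}, and \eqref{small},
\begin{equation}\label{j}
\norm{\bm j}_{L^2(R_-)}\le\frac\kappa{2C_0}+\frac1k .
\end{equation}

\begin{lemma}\label{key}
Fix $\kappa$. If $k$ is large enough, then for all $(\sigma,\vartheta)\in\cK$,
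\[
\norm{\vartheta'}_{L^4(R_-)}\le\kappa,\qquad\norm{\vartheta'}_{L^4(R_+)}\le M .
\]
\end{lemma}

\begin{proof}
Let $\theta=\omega-h_{\sigma,k}$. By \eqref{W} and \eqref{h}, we have $|\bm W_k\cdot\nabla h_{\sigma,k}|\le|\nabla h_{\sigma,k}|/k$ a.e.\ in $R$. Test \eqref{CD} with $\theta$. The term $((\bm\beta+\bm W_k)\cdot\nabla\theta,\theta)$ vanishes, so $\norm{\nabla\theta}_{L^2(R)}\le C$, uniformly in $k$ and on $\cK$.

Suppose the claim fails along a sequence $k\to\infty$, with $(\sigma_k,\vartheta_k)\in\cK$. After passing to a subsequence, $\theta_k\to\theta_\infty$ weakly in $H^1_0(R)$ and strongly in $L^4(R)$. We may also assume that $\bm\beta_k\to\bm\beta_\infty$ uniformly and $\bm j_k\rightharpoonup\bm j_\infty$ in $L^2(R_-)^2$.

Choose uniformly bounded functions $\alpha_k(\eta)$, supported in $\bigcup_iI_i$, that have mean one on every cell and satisfy $|\alpha_k'|\le Ck$. Then $\alpha_k\to1$ weakly-$*$ in $L^\infty$. Let $\zeta\in C_c^\infty(R_+)$. For large $k$, the product $\alpha_k\zeta$ is supported in $K^1_k$, where $h_{\sigma_k,k}$ is locally constant. Testing \eqref{CD} with $\alpha_k\zeta$ and using \eqref{W}, we find
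\[
k^2\Big|\int_R\alpha_k\zeta\,\partial_\xi\theta_k\Big|\le Ck .
\]
Integrate by parts in $\xi$ and pass to the limit. This gives $\int_R\theta_\infty\partial_\xi\zeta=0$, so $\partial_\xi\theta_\infty=0$ in $R_+$. Since $\theta_\infty$ vanishes at $\xi=L$, it vanishes in all of $R_+$. In particular, $\theta_\infty\in H^1_0(R_-)$.

In $R_-$ we have $\vartheta_k'=\theta_k$. Passing to the limit in \eqref{diff} gives $-\Delta\theta_\infty+\bm\beta_\infty\cdot\nabla\theta_\infty=-\nabla\cdot\bm j_\infty$ in $R_-$. Test this with $\theta_\infty$ and use \eqref{j} to obtain
\[
\norm{\theta_\infty}_{L^4(R_-)}\le C_0\norm{\nabla\theta_\infty}_{L^2(R_-)}\le C_0\norm{\bm j_\infty}_{L^2(R_-)}\le\kappa/2 .
\]
In $R_+$ we have $\vartheta_k'=\theta_k+(h_{\sigma_k,k}-h_{\sigma_k})+(h_{\sigma_k}-\omega_{\sigma_k})$. Therefore $\limsup_k\norm{\vartheta'_k}_{L^4(R_+)}\le M-1$. Both bounds in the lemma thus hold for large $k$ in the subsequence, which is a contradiction.
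\end{proof}

\subsubsection{Step 4: Control by blowing and suction.}

\begin{prop}\label{vector}
There is a solution $\by\in\bv+X$ of \eqref{NS} with $\norm{\by-\bv}_{H^1(\Omega\setminus G)}<\varepsilon$. It is smooth up to the boundary near some point of $\Sigma_0$.
\end{prop}

\begin{proof}
Take $k\ge1/\kappa$ so large that Lemma~\ref{key} holds. For $(\sigma,\vartheta)\in\cK$, put
\[
\phi=\cS\vartheta'+\Psi_k,\qquad\text{so that}\quad\Delta\phi=\mu\vartheta'.
\]
Lemmas~\ref{BS} and \ref{key} and \eqref{W} give $\norm\phi_{W^{1,\infty}(R_-)}\le C\kappa$. The drift in \eqref{diff} is bounded on $R_-$, independently of $\kappa$ and $k$. Caccioppoli's inequality, \eqref{j}, and Lemma~\ref{key} therefore bound $\vartheta'$ by $C\kappa$ in $H^1$ on a fixed neighborhood of $\overline{O'}$. By interior regularity for $\Delta$,
\begin{equation}\label{phi}
\norm\phi_{H^3(O')}\le C\kappa .
\end{equation}
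These constants do not depend on $\kappa$ or $k$.

Let $\chi(\xi)$ be smooth, with $\chi=0$ for $\xi\le-2d/3$ and $\chi=1$ for $\xi\ge-d/3$. The gluing error in $R_-$ is
\[
e=\cM(\psi_\sigma+\chi\phi)-(1-\chi)\cM\psi_\sigma-\chi\cM(\psi_\sigma+\phi).
\]
It is supported in $\overline O$. The fourth order terms cancel, and so do all terms that do not contain $\phi$. Up to a smooth coefficient, each remaining term is either a derivative of $\phi$ of order at most three, or a product of two derivatives of $\phi$ and $\psi_\sigma$, of orders at most one and at most three. Hence \eqref{phi} and the embedding $H^3(O')\subset C^1(\overline{O'})$ give $\norm e_{L^2(O')}\le C_1\kappa$, with $C_1$ independent of $\kappa$ and $k$. We now fix $\kappa=\min\{1,\rho/C_1\}$ and then $k$, and define $\sigma'=-e1_{O'}$. Then $(\sigma,\vartheta)\mapsto(\sigma',\vartheta')$ maps $\cK$ into itself.

The set $\cK$ is convex, and it is compact and metrizable in the weak topology. The map is weakly continuous. Indeed, along a weakly convergent sequence, $\bm\beta$ converges uniformly and $h_{\sigma,k}$ converges weakly in $H^1(R)$. By uniqueness for \eqref{CD}, $\vartheta'$ converges in $L^4(R)$. Then $\phi$ and $\psi_\sigma$ converge weakly in $H^3(O')$ and strongly in $C^1(\overline{O'})$, so $e$ converges weakly in $L^2(O')$. The Schauder--Tychonoff theorem gives a fixed point.

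At the fixed point, $\bm\beta+\bm W_k=\nabla^\perp(\psi_\sigma+\phi)$ and $\omega=\mu^{-1}\Delta(\psi_\sigma+\phi)$. Thus \eqref{CD} says that $\cM(\psi_\sigma+\phi)=F+\sigma$ in $R$. Together with \eqref{collar} and $\sigma=-e1_{O'}$, this gives
\begin{equation}\label{glued}
\cM(\psi_\sigma+\chi\phi)=F\quad\text{in }R\cap\{|\eta|<L-1/2\}.
\end{equation}
Let $\widetilde\chi$ be a smooth function that equals one on $\{\xi\le L-1/2,\ |\eta|\le L-1/2\}$ and vanishes near the sides $\xi=L$ and $|\eta|=L$. Define
\[
\by=\bv_\sigma+\nabla^\perp\big((\chi\widetilde\chi\phi)\circ\Phi^{-1}\big)\in\bv+V(\tO).
\]

We check that $\by$ is a solution in $\Omega$. Let $\bp\in\cD(\Omega)$, and let $\zeta$ be the pullback of its stream function in $D$. By \eqref{geometry}, we may normalize $\zeta$ to vanish outside $\{\xi\le L-1,\ |\eta|\le L-1\}$. Let $\chi_0(\xi)$ be smooth, zero for $\xi\le-7d/8$, and one for $\xi\ge-3d/4$. Split $\bp=\bp_1+\bp_2$, where $\bp_1=\nabla^\perp((\chi_0\zeta)\circ\Phi^{-1})\in\cD(\tO)$. Equation \eqref{glued} gives $\langle\cN(\by),\bp_1\rangle=0$. The field $\bp_2$ vanishes on $E$ and on $\Phi(\{\xi>-3d/4\})$. These sets contain the support of $\by-\bv_\sigma$ and the support of the right side of \eqref{family}. Hence $\langle\cN(\by),\bp_2\rangle=\langle\cN(\bv_\sigma),\bp_2\rangle=0$.

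Outside $\overline D$ we have $\by=\bv_\sigma$. Since $\overline D\cap\Omega\subset G$, the estimate follows from \eqref{family}. Finally, $\overline D$ is compact in $\tO$, so it misses some point of $\Sigma_0$. Near that point, $\by$ solves the equations with the smooth force $\bm f$ on both sides of $\Sigma_0$. It is therefore smooth there.
\end{proof}

\subsubsection{Step 5: Smooth boundary data.}

Let $\cA$ be the set of solutions of \eqref{NS} in $\bv+X_\infty+V$. Its elements are smooth in $\Omega\cup\Sigma_0$, so Lemma~\ref{boundary} applies to each of them. For $\by\in\cA$, we write $Q[\by]$ for $Q[\by-\bv]$.

\begin{lemma}\label{smooth}
The solution $\by$ of Proposition~\ref{vector} is a limit in $H^1(\Omega)^2$ of elements of $\cA$.
\end{lemma}

\begin{proof}
Choose $\bm h$ small in $H^1(\Omega)^2$ with $\by+\bm h\in\bv+X_\infty$, and apply Lemma~\ref{boundary} at $\by$. The field $\by+\bm h+\bz_t+\bw$ belongs to $\cA$ if
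\[
(\bw,t)=-T\big(L_{\by}\bm h+\cB(\bm h+\bz_t+\bw,\ \bm h+\bz_t+\bw)\big).
\]
The contraction principle gives a solution with $\norm{(\bw,t)}\le C\norm{\bm h}_{H^1}$.
\end{proof}

\subsubsection{Step 6: The wall layer and its residual.}

Fix $\by\in\cA$ and $q\in C_c^\infty(\Sigma_0)$ with $|q|\le q_0$, where $q_0$ is the absolute constant of Lemma~\ref{cell}. Take $\bz_j$ and $T$ from Lemma~\ref{boundary}, and set $q_t=q-Q[\bz_t]$. Choose $t_0>0$ so that $|q_t|\le2q_0$ for $|t|\le t_0$. Let $a\in C_c^\infty(\Sigma_0)$ satisfy $0\le a\le a_0$, with $a=a_0$ on the supports of $q$ and of all $Q[\bz_j]$.

Let $n$ be the distance to $\Sigma_0$ along the inward normal. We use the coordinates $(s,n)$ in a tube $\cT=I\times(0,n_0)$, where $I\Subset\Sigma_0$ is an open arc containing $\supp a$. We take $n_0$ so small that $\overline\cT\subset\BB$ and the Jacobian of the coordinates lies in $[1/2,2]$. Hardy's inequality along the normals gives
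\begin{equation}\label{hardy}
\norm{\bp/n}_{L^2(\cT)}\le4\norm{\nabla\bp}_{L^2(\Omega)}\qquad\forall\bp\in V .
\end{equation}

\begin{lemma}\label{layer}
For small $\delta>0$ and $|t|\le t_0$, there is a field $\bm U_{t,\delta}\in X_\infty$ supported in $\overline\cT$. It is continuous in $t$ with values in $C^1(\overline\Omega)^2$, and satisfies $Q[\bm U_{t,\delta}]=q_t$,
\begin{gather}
n|\bm U_{t,\delta}|\le m_\delta:=\tfrac1{16}e^{-n/(4\delta)}+C\delta\quad\text{in }\cT,\label{U}\\
\norm{\cN(\by+\bz_t+\bm U_{t,\delta})-\cN(\by+\bz_t)}_{V'}\le C\delta^{1/2}.\label{res}
\end{gather}
The constant $C$ does not depend on $t$ or $\delta$.
\end{lemma}

\begin{proof}
Put $X=s/\delta$, $Y=n/\delta$, and
\[
\Theta(s;X,Y)=\Theta\big(a(s),\hat b(q_t(s))\big)(X,Y).
\]
By Lemma~\ref{cell}, this function equals $q_t(s)$ at $Y=0$ and vanishes for $s\notin\supp a$. Let $\chi(n)$ be a cutoff that equals one near $0$ and vanishes near $n_0$. We take $\bm U_{t,\delta}=\nabla^\perp Z$, where
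\[
Z=\chi(n)\big[\Theta(s;X,Y)+\delta\,\Theta_1(s;X,Y)-\delta\,c_1(s)\big].
\]
The corrector $\Theta_1(s;\cdot)\in E^\infty_{1/4}$ will be constant on $Y=0$, and $c_1(s)$ is that constant. Thus $Z=q_t$ at $n=0$.

Let $\psi_t$ be a stream function of $\by+\bz_t$ in $\cT$. It is smooth on $\overline\cT$, uniformly in $t$. By \eqref{curl}, the curl of the difference in \eqref{res} is
\[
\mathfrak r=-\Delta^2Z+\{Z,\Delta Z\}+\{\psi_t,\Delta Z\}+\{Z,\Delta\psi_t\}.
\]
Write this in the coordinates $(s,n)$. Replace $\partial_s$ by $\partial_s+\delta^{-1}\partial_X$ and $\partial_n$ by $\delta^{-1}\partial_Y$, and expand the metric coefficients and $\nabla\psi_t$ about $n=0$, using $n=\delta Y$. The coefficient of $\delta^{-4}$ is $-\Delta^2\Theta+\{\Theta,\Delta\Theta\}$, with the operators acting in $(X,Y)$. It vanishes by Lemma~\ref{cell}(i). The coefficient of $\delta^{-3}$ is
\[
-\Delta^2\Theta_1+\{\Theta,\Delta\Theta_1\}+\{\Theta_1,\Delta\Theta\}+H(s;X,Y).
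\]
Here $H$ is a finite sum of derivatives of $\Theta$ and products of two such derivatives. Each is multiplied by $1$ or $Y$, and by a smooth function of $s$ built from the curvature and $\nabla\psi_t(s,0)$. Since $\Theta(s;\cdot)\in E^\infty_{1/2}$, we have $H(s;\cdot)\in E^\infty_{1/4}$, smoothly in $(s,t)$. Also $H=0$ for $s\notin\supp a$. We define $\Theta_1$ by Lemma~\ref{cell}(iii), so that this coefficient vanishes too.

Every remaining term that contains $\Theta$ or $\Theta_1$ is of order at most $\delta^{-2}$ and decays exponentially in $Y$. The terms that contain neither are $O(\delta)$. Where $\chi\ne1$, the profiles are exponentially small in $1/\delta$. Therefore
\[
|\mathfrak r|\le C\delta^{-2}(1+Y)^2e^{-Y/4}+C\delta,\qquad\text{and so}\qquad\norm{n^2\mathfrak r}_{L^2(\cT)}\le C\delta^{1/2}.
\]
Let $\bp\in\cD(\Omega)$. In $\cT$ we can write $\bp=\nabla^\perp\zeta$, with $\zeta=0$ near $n=0$. The field $\bm U_{t,\delta}$ vanishes near the other three sides of $\cT$. After an integration by parts, the functional in \eqref{res} takes the value $-\int_\cT\mathfrak r\zeta$ at $\bp$. Two applications of Hardy's inequality give $\norm{\zeta/n^2}_{L^2(\cT)}\le C\norm{\nabla\bp}_{L^2}$, and \eqref{res} follows.

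Finally, $n|\nabla Z|\le2Y|\nabla_{X,Y}\Theta|+C\delta$. Lemma~\ref{cell}(ii) gives \eqref{U}.
\end{proof}

\subsubsection{Step 7: Removal of the normal velocity.}

\begin{prop}\label{shift}
Let $\by\in\cA$, let $q\in C_c^\infty(\Sigma_0)$ with $|q|\le q_0$, and let $\varepsilon>0$. There is $\by'\in\cA$ with
\[
Q[\by']=Q[\by]+q,\qquad\norm{\by'-\by}_{H^1(\Omega\setminus\BB)}<\varepsilon .
\]
\end{prop}

\begin{proof}
We seek $\by'=\by+\bz_t+\bm U_{t,\delta}+\bw$ with $\bw\in V$ and $|t|\le t_0$. Every such field has the required value of $Q$. Let $\bm r_{t,\delta}$ be the functional in \eqref{res}, and define $\cE_{t,\delta}:V\to V'$ by $\cE_{t,\delta}\bw=\cB(\bm U_{t,\delta},\bw)+\cB(\bw,\bm U_{t,\delta})$. Then
\[
\cN(\by')=L_{\by}(\bz_t+\bw)+\cB(\bz_t+\bw,\bz_t+\bw)+\cE_{t,\delta}\bw+\bm r_{t,\delta}.
\]
It is therefore enough to solve
\begin{equation}\label{fixed}
(\bw,t)=-T\big(\cB(\bz_t+\bw,\bz_t+\bw)+\cE_{t,\delta}\bw+\bm r_{t,\delta}\big).
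\end{equation}

The norm of $T$ depends on $\by$ and may be large, so the term $\cE_{t,\delta}$ requires some care. By \eqref{U},
\[
|\langle\cE_{t,\delta}\bw,\bp\rangle|\le\norm{\nabla\bw}_{L^2}\norm{m_\delta\bp/n}_{L^2(\cT)}+\norm{\bw/n}_{L^2(\cT)}\norm{m_\delta\nabla\bp}_{L^2(\cT)}.
\]
With \eqref{hardy}, this gives $\norm{\cE_{t,\delta}}\le1/2+C\delta$. By dominated convergence, it also gives $\cE_{t,\delta}^*\bp\to0$ as $\delta\to0$, for each $\bp\in V$ and uniformly in $t$. The operator $T_c=T-(A^{-1},0)$ is compact, so $\norm{T_c\cE_{t,\delta}}=\norm{\cE^*_{t,\delta}T_c^*}\to0$ uniformly in $t$. Since $A:V\to V'$ is an isometry, we conclude that $\norm{T\cE_{t,\delta}}\le3/4$ for small $\delta$.

On the ball of radius $\varrho\le t_0$ in $V\times\R^m$, the right side of \eqref{fixed} has norm at most $C\varrho^2+3\varrho/4+C\delta^{1/2}$. If we choose first $\varrho$ and then $\delta$ small, this is at most $\varrho$. For fixed $\delta$ the map is weakly continuous, because $V$ embeds compactly in $L^4(\Omega)^2$. The Schauder--Tychonoff theorem gives a solution. Outside $\BB$ we have $\by'-\by=\bz_t+\bw$, which has $H^1$ norm at most $C\varrho$.
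\end{proof}

We can now complete the proof of Theorem~\ref{main}. Apply Proposition~\ref{vector} with $\varepsilon/2$, and then Lemma~\ref{smooth}. This gives $\by_0\in\cA$ with $\norm{\by_0-\bv}_{H^1(\Omega\setminus G)}<\varepsilon/2$. Choose an integer $N$ with $|Q[\by_0]|\le Nq_0$. Since $q_0$ does not depend on the solution, we can apply Proposition~\ref{shift} $N$ times, with $q=-Q[\by_0]/N$ and tolerance $\varepsilon/(2N)$. We obtain $\by\in\cA$ with $Q[\by]=0$. Thus $\by-\bv=u\bm\tau$ on $\Gamma$ for some $u\in C_c^\infty(\Sigma_0)$. Since $\Omega\setminus G\subset\Omega\setminus\BB$, we also have $\norm{\by-\bv}_{H^1(\Omega\setminus G)}<\varepsilon$.\qed

\subsection{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary~\ref{runge}]
Since $\Omega\setminus K$ is connected, so is $\R^2\setminus K$. Hence $K$ is covered by finitely many smooth Jordan domains whose closures are disjoint and lie in the part of $\Omega$ where $\bv$ is a solution. Let $K'$ be the union of these closures. Then $G=\Omega\setminus K'$ is connected, and $\bv$ has a stream function $\psi$ near $K'$. Let $\chi\in C_c^\infty(\Omega)$ equal one near $K'$ and be supported where $\psi$ is defined. For a small enough disc $\BB$, the pair $(\nabla^\perp(\chi\psi),\chi\pi)$ satisfies {\bf(A1)}--{\bf(A3)} and has zero trace. Theorem~\ref{main} gives solutions of \eqref{state} that converge to $\bv$ in $H^1(K')^2$. They are bounded in every $C^j$ norm near $K$ by interior regularity, so they converge in $C^j(K)$.
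\end{proof}

\begin{proof}[Proof of Corollary~\ref{limit}]
Every state belongs to $\mathcal F$, which gives the lower bound for each $\gamma$. Conversely, let $\bv\in\mathcal F$ and $\varepsilon>0$. Corollary~\ref{runge} gives an admissible pair $(\by,u)$, independent of $\gamma$, with $\norm{\by-\bv}_{L^2(\Omega_o)}<\varepsilon$. Hence $\limsup_{\gamma\to0}m_\gamma\le\frac12\big(\norm{\bv-\by_d}_{L^2(\Omega_o)}+\varepsilon\big)^2$.
\end{proof}

\section{An Example}\label{sec:stokes}

We show that the convection term is essential. Let $\Omega$ be the unit disc, let $\bm f=0$, and let $\Omega_o\Subset\Omega$ be any disc. Take the uniform flow $\by_d=\nabla^\perp x_1$ as the target. By Corollary~\ref{limit}, $m_\gamma\to0$ for every $\nu>0$ and every arc $\Sigma$.

\begin{prop}
The distance in $L^2(\Omega_o)^2$ from $\by_d$ to the set of all $H^1$ solutions of the unforced Stokes equations in $\Omega$ with $\by\cdot\bm n=0$ on $\Gamma$ is positive.
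\end{prop}

\begin{proof}
Such a solution has a biharmonic stream function $\psi$ that vanishes on $\Gamma$. Each Fourier mode of $\psi$ is a multiple of $(1-r^2)r^{|l|}e^{\mathrm il\theta}$. Therefore $\Lambda\psi=0$, where $\Lambda\psi=\Delta\big(\psi/(1-|x|^2)\big)$. Suppose $\nabla^\perp\psi_j\to\by_d$ in $L^2(\Omega_o)^2$. Then $\psi_j+c_j\to x_1$ in $H^1(\Omega_o)$ for suitable constants $c_j$. Applying $\Lambda$, we find that $\Lambda x_1$ is a constant multiple of $\Lambda1$ in $\Omega_o$. This is impossible, because
\[
\Lambda x_1=\frac{8x_1}{(1-|x|^2)^3},\qquad\Lambda1=\frac{4(1+|x|^2)}{(1-|x|^2)^3}.\qedhere
\]
\end{proof}

For the Stokes equations, the optimal cost therefore stays bounded away from zero as $\gamma\to0$, even if the whole wall is controlled. The Stokes model thus predicts an obstruction that is absent from the Navier--Stokes equations at every viscosity.

\section{Conclusion}

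We proved that a steady tangential motion of an arbitrarily small wall arc can reproduce, to any accuracy, every local steady Navier--Stokes flow on a compact set with connected complement in a planar container. We used this to find the limit of the optimal cost as the control penalty tends to zero. The proof combines a uniform estimate for a convection diffusion equation with a cubic pumping effect at the wall.

Several questions remain open. Our argument is qualitative. It gives no bound for the control in terms of the accuracy, and so no rate in Corollary~\ref{limit}. Such a bound would also indicate how fine a mesh is needed as $\gamma\to0$ for methods such as those in \cite{HMSZ,GHMSZ}. We do not know whether the steady states can be chosen to be stable. Finally, Step 3 uses the absence of vortex stretching, and our proof does not cover three dimensional containers.

\end{document}
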